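\documentclass[a4paper]{amsart}
\usepackage[colorlinks,citecolor=blue,urlcolor=black,linkcolor=black]{hyperref}
\usepackage{amssymb}

\newtheorem*{thma}{Main Theorem}
\newtheorem*{cora}{Corollary A}
\newtheorem*{corb}{Corollary B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}{Claim}[thm]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\nacc}{nacc}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\cov}{cov}

\newcommand\s{\subseteq}
\newcommand\br{\blacktriangleright}
\newcommand*\axiomfont[1]{\textsf{\textup{#1}}}
\newcommand\gch{\axiomfont{GCH}}
\renewcommand\mid{\mathrel{|}\allowbreak}

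\title{Souslin trees at successors of uncountable cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that for every uncountable cardinal $\lambda$, if $2^\lambda=\lambda^+$ and $\square(\lambda^+)$ holds, then there is a $\lambda^+$-Souslin tree.
Under $\gch$, the weaker principle $\square(\lambda^+,{<}\lambda)$ suffices, even when $\lambda$ is singular.
Our main theorem removes the hypothesis $\lambda^{<\lambda}=\lambda$ from a theorem of Rinot,
and settles a question of Schimmerling for all weak squares of width less than $\lambda$.
\end{abstract}

\maketitle
\section*{Introduction}

Gregory \cite{Gre} constructed a $\lambda^+$-Souslin tree from $\lambda^{<\lambda}=\lambda>\aleph_0$, $2^\lambda=\lambda^+$
and a non-reflecting stationary subset of $E^{\lambda^+}_{<\lambda}$.
Rinot \cite{R17} constructed one from $\gch$ and $\square(\lambda^+)$, for any uncountable $\lambda$.
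In \cite{R19} he unified the two results for regular $\lambda$. He kept Gregory's arithmetic hypotheses, and replaced the non-reflecting set by a
$\square(\lambda^+,\lambda)$-sequence $\langle\mathcal C_\alpha\mid\alpha<\lambda^+\rangle$
such that $|\mathcal C_\alpha|<\lambda$ for stationarily many $\alpha\in E^{\lambda^+}_{<\lambda}$.

The hypothesis $\lambda^{<\lambda}=\lambda$ limits this theorem in two ways.
The first concerns cardinal arithmetic below $\lambda$.
For $\square(\lambda^+)$ the hypothesis was later weakened in \cite{R22}, where it is shown, for instance, that $\mathfrak b<2^{\aleph_1}=\aleph_2$ and $\square(\aleph_2)$ yield an $\aleph_2$-Souslin tree.
That proof uses an ideal which, at $\aleph_2$, contains a stationary set only when $\mathfrak b=\aleph_1$.

The second is that singular cardinals are left out.
For singular $\lambda$, Jensen \cite{Jen} obtained a $\lambda^+$-Souslin tree from $\gch$ and $\square_\lambda$,
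and Schimmerling \cite{Sch} asked how far $\square_\lambda$ can be weakened along the hierarchy $\square_{\lambda,{<}\mu}$.
The case of $\square_{\aleph_\omega,\omega}$ is singled out as an open problem in \cite{R11}.
Assuming $\gch$, Brodsky and Rinot obtained a $\lambda$-distributive $\lambda^+$-Aronszajn tree from $\square(\lambda^+,{<}\lambda)$ \cite{BR2},
and a $\lambda^+$-Souslin tree from $\square^*_\lambda$ together with a non-reflecting stationary subset of $E^{\lambda^+}_{\neq\cf(\lambda)}$ \cite{BR3}.

We address both limitations. The word \emph{tame} below refers to a covering property (Definition~\ref{tame}).
It holds for every singular cardinal that is a strong limit or is not a fixed point of the aleph function.

\begin{thma}
Let $\lambda$ be an uncountable cardinal with $2^\lambda=\lambda^+$, and let $\vec{\mathcal C}$ be a $\square(\lambda^+,\lambda)$-sequence.
Each of the following implies that there is a $\lambda^+$-Souslin tree:
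\begin{enumerate}
\item $|\mathcal C_\alpha|<\cf(\lambda)$ for stationarily many $\alpha\in E^{\lambda^+}_{\neq\cf(\lambda)}$;
\item $\lambda$ is singular and tame, and $|\mathcal C_\alpha|<\lambda$ for stationarily many $\alpha<\lambda^+$.
\end{enumerate}
\end{thma}

For regular $\lambda$, Clause~(1) is the theorem of \cite{R19} with the hypothesis $\lambda^{<\lambda}=\lambda$ deleted.
Clause~(2) puts no restriction on cofinalities. It therefore also allows the non-reflecting set of \cite{BR3} to lie in $E^{\lambda^+}_{\cf(\lambda)}$ (see Proposition~\ref{nonreflecting}).

\begin{cora}
For every uncountable cardinal $\lambda$, if $2^\lambda=\lambda^+$ and $\square(\lambda^+)$ holds, then there is a $\lambda^+$-Souslin tree.

In particular, the statement ``$2^{\aleph_1}=\aleph_2$ and there are no $\aleph_2$-Souslin trees'' is equiconsistent with the existence of a weakly compact cardinal.
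\end{cora}

\begin{corb}
Let $\lambda$ be an uncountable cardinal that is regular, or a strong limit, or smaller than $\aleph_\lambda$.
If $2^\lambda=\lambda^+$ and $\square(\lambda^+,{<}\lambda)$ holds, then there is a $\lambda^+$-Souslin tree.

In particular, under $\gch$, each of $\square(\lambda^+,{<}\lambda)$ and $\square_{\lambda,{<}\lambda}$ yields a $\lambda^+$-Souslin tree, for every uncountable cardinal $\lambda$.
\end{corb}

For regular $\lambda$, $\gch$ provides a $\square(\lambda^+,\lambda)$-sequence with $|\mathcal C_\alpha|=1$ for all $\alpha\in E^{\lambda^+}_\lambda$.
So if either restriction in Clause~(1) could be dropped, then $\gch$ alone would produce a $\lambda^+$-Souslin tree.
According to the preprint \cite{AG} of Asper\'o and Golshani, it does not.
For singular $\lambda$, we leave two questions open.
We do not know whether $\gch+\square^*_\lambda$ suffices; this is the one remaining case of Schimmerling's question.
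We also do not know whether tameness can be omitted from Clause~(2), or whether it can fail.

\subsection*{Notation and conventions}
From now on, $\lambda$ is an uncountable cardinal and $\kappa:=\lambda^+$.
For each $\beta<\kappa$ we fix an injection $e_\beta:\beta\rightarrow\lambda$.
We let $E^\kappa_\theta:=\{\alpha<\kappa\mid\cf(\alpha)=\theta\}$, and define $E^\kappa_{<\theta}$ and $E^\kappa_{\neq\theta}$ likewise.
For a set of ordinals $C$, $\acc^+(C)$ is the set of nonzero $\alpha<\sup(C)$ with $\sup(C\cap\alpha)=\alpha$.
We put $\acc(C):=C\cap\{\alpha>0\mid\sup(C\cap\alpha)=\alpha\}$ and $\nacc(C):=C\setminus\acc(C)$.
For clubs $C,D$ in $\alpha$, $C=^*D$ means that $C\setminus\epsilon=D\setminus\epsilon$ for some $\epsilon<\alpha$.

A \emph{pair} is an element $g$ of $[\kappa]^2$, and we write $g^-<g^+$ for its two members.
A \emph{gap} of $C$ is a pair of consecutive elements of $C$, and $\gap(C)$ is the set of all gaps of $C$.
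A set $G$ of pairs is \emph{cofinal in $\alpha$} iff $\sup\{g^-\mid g\in G\}=\alpha$.
For a club $E\s\kappa$, a pair $g$ is \emph{$E$-wide} iff $E\cap(g^-,g^+]\neq\emptyset$.
Note that if $E$ consists of closure points of $f:\kappa\rightarrow\kappa$, then $f(g^-)<g^+$ for every $E$-wide $g$.

\section{Square principles and Souslin trees}

\begin{defn}
A sequence $\vec{\mathcal C}=\langle\mathcal C_\alpha\mid\alpha\in\acc(\kappa)\rangle$ is \emph{coherent} iff for every $\alpha\in\acc(\kappa)$:
\begin{itemize}
\item $\mathcal C_\alpha$ is a nonempty family of at most $\lambda$ many clubs in $\alpha$;
\item $C\cap\bar\alpha\in\mathcal C_{\bar\alpha}$ whenever $C\in\mathcal C_\alpha$ and $\bar\alpha\in\acc(C)$.
\end{itemize}
It is a \emph{$\square(\kappa,\lambda)$-sequence} iff, in addition, no club $D\s\kappa$ satisfies $D\cap\alpha\in\mathcal C_\alpha$ for all $\alpha\in\acc(D)$.
\end{defn}

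For $\mu\le\kappa$, the principle $\square(\kappa,{<}\mu)$ says that there is a $\square(\kappa,\lambda)$-sequence with $|\mathcal C_\alpha|<\mu$ for all $\alpha$.
The stronger principle $\square_{\lambda,{<}\mu}$ also requires all the clubs to have order-type at most $\lambda$.
As usual, $\square(\kappa)$ is $\square(\kappa,{<}2)$, $\square_{\lambda,\mu}$ is $\square_{\lambda,{<}\mu^+}$, and $\square^*_\lambda$ is $\square_{\lambda,\lambda}$.

The next proposition relates Clause~(2) of the Main Theorem to \cite{BR3}.

\begin{prop}\label{nonreflecting}
Suppose that $\lambda$ is a singular strong limit, $\square^*_\lambda$ holds, and $S\s\acc(\kappa)$ is stationary and non-reflecting.
Then there is a $\square(\kappa,\lambda)$-sequence $\vec{\mathcal D}$ with $|\mathcal D_\alpha|=1$ for all $\alpha\in S$.
\end{prop}
\begin{proof}
Since $\lambda$ is singular, it is well known that $\square^*_\lambda$ has a witness $\vec{\mathcal C}$ all of whose clubs have order-type less than $\lambda$ (see the introduction of \cite{BR2}).
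Let $\mathcal D_\alpha$ consist of all clubs $D$ in $\alpha$ that are contained in a member of $\mathcal C_\alpha$ and satisfy $\acc(D)\cap S=\emptyset$.
This family is nonempty since $S$ does not reflect, and it has size at most $\lambda\cdot2^{<\lambda}=\lambda$.
For $\alpha\in S$, discard all members of $\mathcal D_\alpha$ but one.
The resulting sequence is coherent, because no accumulation point of any of its clubs lies in $S$.
The bound on the order-types makes it a $\square(\kappa,\lambda)$-sequence.
\end{proof}

We now define the covering property used in Clause~(2).

\begin{defn}\label{tame}
A singular cardinal $\lambda$ is \emph{tame} iff there is an infinite cardinal $\chi<\lambda$ with the following property.
For every cardinal $\theta<\lambda$ there are a cardinal $\nu<\lambda$ and a family $\mathcal P\s[\lambda]^{\le\nu}$ of size at most $\lambda$,
such that every $x\in[\lambda]^{\le\theta}$ is covered by the union of at most $\chi$ members of $\mathcal P$.
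\end{defn}

In the notation of \cite{Sh:g}, the requirement is that $\cov(\lambda,\nu^+,\theta^+,\chi^+)\le\lambda$.

\begin{prop}\label{tameprop}
If $\lambda$ is singular, and either $\lambda$ is a strong limit or $\lambda<\aleph_\lambda$, then $\lambda$ is tame.
\end{prop}
\begin{proof}
Let $\theta<\lambda$ be infinite. In both cases we take $\nu:=\theta$.

$\br$ If $\lambda$ is a strong limit, let $\chi:=\cf(\lambda)$ and $\mathcal P:=\bigcup_{\tau<\lambda}[\tau]^{\le\theta}$.

$\br$ If $\lambda=\aleph_\delta$ with $\delta<\lambda$, let $\chi:=|\delta|$.
By induction on cardinals $\tau\le\lambda$, we find $\mathcal P_\tau\s[\tau]^{\le\theta}$ of size at most $\lambda$
such that each $x\in[\tau]^{\le\theta}$ is covered by at most $\chi$ of its members.
For $\tau\le\theta$, take $\{\tau\}$.
For $\tau>\theta$, copy $\mathcal P_{|\alpha|}$ to $\alpha$ by a bijection, for every $\alpha<\tau$, and let $\mathcal P_\tau$ be the union of the copies.
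This works because each $x\in[\tau]^{\le\theta}$ is a union of at most $\chi$ bounded subsets of $\tau$:
a successor $\tau$ is regular, and a limit $\tau$ has cofinality at most $\chi$.
\end{proof}

As in \cite{R19}, our trees come from a principle of Brodsky and Rinot.

\begin{defn}[\cite{BR1}]
A coherent sequence $\vec{\mathcal D}$ \emph{hits} a set $X\s\kappa$ iff there is $\alpha\in\acc(\kappa)$ such that $\sup(\nacc(D)\cap X)=\alpha$ for every $D\in\mathcal D_\alpha$.
The principle $\boxtimes^*(\kappa)$ says that some coherent sequence hits every cofinal subset of $\kappa$.
\end{defn}

\begin{fact}\label{facts}
\begin{enumerate}
\item \textup{(\cite[Proposition~2.2]{BR1})} If $\boxtimes^*(\kappa)$ and $\diamondsuit(\kappa)$ hold, then there is a $\kappa$-Souslin tree.
\item \textup{(Shelah \cite{Sh922})} If $2^\lambda=\kappa$, then $\diamondsuit(\kappa)$ holds.
\end{enumerate}
\end{fact}

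\section{Proof of the Main Theorem: the first clause}

We need only a weak form of club guessing. It comes from the analysis of amenable sequences in \cite{BR2},
and its proof is the last case in the proof of \cite[Lemma~2.2]{R19}.

\begin{lemma}\label{wide}
Suppose that $\vec{\mathcal C}$ is a $\square(\kappa,\lambda)$-sequence, and that $S\s\acc(\kappa)$ is a stationary set with $|\mathcal C_\alpha|<\lambda$ for all $\alpha\in S$.
Then for every club $E\s\kappa$, the following set is stationary:
\[S(E):=\{\alpha\in S\mid\text{for all }C\in\mathcal C_\alpha\text{, the $E$-wide gaps of $C$ are cofinal in }\alpha\}.\]
\end{lemma}
\begin{proof}
Otherwise, Fodor's lemma gives a stationary $S'\s S$, an ordinal $\epsilon$, and for each $\delta\in S'$ a club $C_\delta\in\mathcal C_\delta$,
such that $\epsilon\in C_\delta$ and no gap $g$ of $C_\delta$ with $g^-\ge\epsilon$ is $E$-wide.
Every ordinal in $(\epsilon,\delta)\setminus\acc(C_\delta)$ lies in $(g^-,g^+]$ for such a gap $g$.
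Hence $E\cap(\epsilon,\delta)\s\acc(C_\delta)$.

Let $B:=(S\cap E)\setminus(\epsilon+1)$. For $\beta\in B$, put $T_\beta:=\{C_\delta\cap\beta\mid\delta\in S',\ \delta>\beta\}$, so that $T_\beta\s\mathcal C_\beta$.
Under end-extension, the sets $T_\beta$ are the levels of a tree of height $\kappa$, and each has size less than $\lambda$.
By Kurepa's lemma \cite[Proposition~7.9]{Kan}, such a tree has a cofinal branch. The union $D$ of this branch is a club in $\kappa$.
For every $\alpha\in\acc(D)$ there is $\delta\in S'$ above $\alpha$ with $D\cap\alpha=C_\delta\cap\alpha$, and so $D\cap\alpha\in\mathcal C_\alpha$. This is a contradiction.
\end{proof}

Our substitute for cardinal arithmetic is to predict by the least hypothesis that has not yet been refuted.
This is a familiar device; see, e.g., \cite{HT}.
The idea of running through a long sequence of failed attempts, while the counterexamples eliminate candidates,
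is taken from Shelah's proof of Fact~\ref{facts}(2).

\begin{lemma}\label{least}
Suppose that $\langle A_\xi\mid\xi\le\theta\rangle$ is a $\s$-decreasing sequence of subsets of a well-ordered set $(A,\prec)$, and that $a\in A_\theta$. Then
\[|\{\xi<\theta\mid\min(A_\xi)\notin A_{\xi+1}\}|\le|\{b\in A\mid b\prec a\}|.\]
\end{lemma}
\begin{proof}
The map $\xi\mapsto\min(A_\xi)$ injects the first set into the second.
\end{proof}

Suppose that $A$ is a well-ordered set of functions from $\theta$ to $\kappa$, and that $t:\xi\rightarrow\kappa$ for some $\xi<\theta$.
Let $p(A,t):=b(\xi)$ for the least $b\in A$ that extends $t$, and let $p(A,t):=0$ if there is no such $b$.
For $a\in A$, the set of \emph{mistakes} is
\[M(A,a):=\{\xi<\theta\mid p(A,a\restriction\xi)\neq a(\xi)\}.\]
Applying Lemma~\ref{least} to $A_\xi:=\{b\in A\mid b\restriction\xi=a\restriction\xi\}$, we get
\begin{equation}\label{mistakes}
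|M(A,a)|\le|\{b\in A\mid b\prec a\}|.
\end{equation}

\begin{defn}
A \emph{predictor} is a function $F:[\kappa]^2\rightarrow\kappa$ with $F(g)<g^+$ for every $g$.
When we define a predictor by a formula, it is understood that any value $\ge g^+$ is replaced by $0$.
\end{defn}

\begin{thm}\label{first}
Suppose that $2^\lambda=\kappa$, that $\vec{\mathcal C}$ is a $\square(\kappa,\lambda)$-sequence, and that
$S:=\{\alpha\in\acc(\kappa)\cap E^\kappa_{\neq\cf(\lambda)}\mid|\mathcal C_\alpha|<\cf(\lambda)\}$ is stationary.
Then $\boxtimes^*(\kappa)$ has a witness $\vec{\mathcal D}$ with $|\mathcal D_\alpha|\le|\mathcal C_\alpha|$ for all $\alpha$.
\end{thm}
\begin{proof}
As in \cite{R17,R19}, we move the non-accumulation points of the given clubs.
For a predictor $F$ and a club $C$ in $\alpha$, obtain $C^F$ from $C$ by replacing $g^+$ with $F(g)$, for every $g\in\gap(C)$ such that $F(g)>g^-$.
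Then $C^F$ has exactly one point in $(g^-,g^+]$ for each $g\in\gap(C)$.
So $C^F$ is a club in $\alpha$, $\acc(C^F)=\acc(C)$, and $C^F\cap\bar\alpha=(C\cap\bar\alpha)^F$ for all $\bar\alpha\in\acc(C)$.
It follows that the families $\mathcal C^F_\alpha:=\{C^F\mid C\in\mathcal C_\alpha\}$ form a coherent sequence $\vec{\mathcal C}^F$.
Towards a contradiction, suppose that no such sequence witnesses $\boxtimes^*(\kappa)$.

As $\kappa^\lambda=\kappa$, we may fix an injective enumeration $\langle a_\gamma\mid\gamma<\kappa\rangle$ of ${}^\lambda\kappa$.
For $\beta<\kappa$, well-order $A^\beta:=\{a_\gamma\mid\gamma<\beta\}$ according to the value of $e_\beta(\gamma)$.
Every member of $A^\beta$ then has fewer than $\lambda$ predecessors.
By recursion on $\xi<\lambda$, define:
\begin{itemize}
\item a predictor $F_\xi$, by $F_\xi(g):=p(A^{g^+},\langle f_\zeta(g^-)\mid\zeta<\xi\rangle)$;
\item a cofinal set $X_\xi\s\kappa$ that is not hit by $\vec{\mathcal C}^{F_\xi}$;
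\item a function $f_\xi:\kappa\rightarrow\kappa$, by $f_\xi(\eta):=\min(X_\xi\setminus(\eta+1))$.
\end{itemize}
Define $f:\kappa\rightarrow\kappa$ by $a_{f(\eta)}=\langle f_\xi(\eta)\mid\xi<\lambda\rangle$.
Let $E$ be the club of common closure points of $f$ and all the $f_\xi$.

If $g$ is $E$-wide, then $a_{f(g^-)}\in A^{g^+}$.
By \eqref{mistakes}, the set $M_g:=M(A^{g^+},a_{f(g^-)})$ has size less than $\lambda$. For every $\xi\in\lambda\setminus M_g$, we have
\[F_\xi(g)=f_\xi(g^-)\in X_\xi\cap(g^-,g^+).\]

Using Lemma~\ref{wide}, pick $\alpha\in S(E)$, and note that $\cf(\alpha)<\lambda$.
For each $C\in\mathcal C_\alpha$, choose a set $G_C$ of $E$-wide gaps of $C$ that is cofinal in $\alpha$ and has order-type $\cf(\alpha)$.
Since $\cf(\alpha)\neq\cf(\lambda)$, we may thin out $G_C$, keeping it cofinal, so that $\sup\{|M_g|\mid g\in G_C\}<\lambda$.
Then $M_C:=\bigcup_{g\in G_C}M_g$ has size less than $\lambda$.
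Since $|\mathcal C_\alpha|<\cf(\lambda)$, some $\xi<\lambda$ lies outside $M_C$ for all $C\in\mathcal C_\alpha$.
For all $C\in\mathcal C_\alpha$ and $g\in G_C$, we then have $F_\xi(g)\in\nacc(C^{F_\xi})\cap X_\xi$.
So $\vec{\mathcal C}^{F_\xi}$ hits $X_\xi$, contrary to the choice of $X_\xi$.
\end{proof}

\section{Proof of the Main Theorem: the second clause}

Throughout this section, $\lambda$ is singular and tame, $2^\lambda=\kappa$, and $\vec{\mathcal C}$ is a $\square(\kappa,\lambda)$-sequence with $|\mathcal C_\alpha|<\lambda$ for stationarily many $\alpha$.
Since $\cf(\alpha)<\lambda$ for all $\alpha<\kappa$, we may fix a cardinal $\chi$ with $\cf(\lambda)\le\chi<\lambda$ that witnesses tameness,
and a stationary $S\s\acc(\kappa)$ such that $|\mathcal C_\alpha|\le\chi$ and $\cf(\alpha)\le\chi$ for all $\alpha\in S$.
Fix also an increasing sequence $\langle\lambda_n\mid n<\cf(\lambda)\rangle$ of infinite cardinals converging to $\lambda$.

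The preceding proof breaks down when $|\mathcal C_\alpha|\ge\cf(\lambda)$, because the sets $M_C$ may cover $\lambda$.
The remedy is to fill each gap with a closed set, instead of placing a single point in it.
One such filling can act on many hypotheses at once, and $\chi$ fillings will suffice to act on all of them (Lemma~\ref{menus}).
The prediction of a good filling then makes at most $\chi$ mistakes.
The filled clubs have new accumulation points, and Lemma~\ref{filling} takes care of those.

We begin by subdividing gaps, in the manner of Todorcevic's walks \cite{Tod}.
Fix $C_\beta\in\mathcal C_\beta$ for each $\beta\in\acc(\kappa)$, and let $C_{\beta+1}:=\{\beta\}$ for all $\beta<\kappa$.
For a pair $g$, let $C_g:=\{g^-\}\cup(C_{g^+}\setminus g^-)$, and define
\[G^0(g):=\{g\},\qquad G^{m+1}(g):=\bigcup\{G^m(h)\mid h\in\gap(C_g)\}.\]
If $m>0$ and $h\in G^m(g)$, then $g^-\le h^-<h^+<g^+$.
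For every limit ordinal $\alpha\in(g^-,g^+]$, one of the following holds:
\begin{enumerate}
\item[(a)] $C_{g^+}\cap\alpha\in\mathcal C_\alpha$ and $C_g\cap\alpha=^*C_{g^+}\cap\alpha$;
\item[(b)] $\alpha\in(h^-,h^+]$ for some $h\in\gap(C_g)$.
\end{enumerate}
Indeed, (a) holds if $\alpha=g^+$ or $\alpha\in\acc(C_{g^+})$, and (b) holds otherwise.

\begin{defn}
A \emph{barrier at} $\alpha\in\acc(\kappa)$ is a set $Z\s[\alpha]^2$ of size at most $\chi$
such that $Z\cap\gap(C)$ is cofinal in $\alpha$ for every $C\in\mathcal C_\alpha$.
\end{defn}

\begin{lemma}\label{barriers}
\begin{enumerate}
\item For every club $E\s\kappa$ and every $\epsilon<\kappa$, there is a barrier, at some $\alpha>\epsilon$, that consists of $E$-wide pairs $h$ with $h^->\epsilon$.
\item If $Z$ is a barrier at $\alpha$ and $g^-<\alpha\le g^+$, then $Z\cap G^m(g)\neq\emptyset$ for some $m>0$.
\item For every club $E\s\kappa$ there is a club $E'\s\kappa$ such that, for every $E'$-wide pair $g$ and every $m<\omega$, some member of $G^m(g)$ is $E$-wide.
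\end{enumerate}
\end{lemma}
\begin{proof}
(1) Pick $\alpha\in S(E)$ above $\epsilon$. From each $C\in\mathcal C_\alpha$, collect a cofinal set of $\cf(\alpha)$ many $E$-wide gaps above $\epsilon$.

(2) Use induction on $g^+$. In case (a), $Z$ meets $\gap(C_g)=G^1(g)$. In case (b), apply the induction hypothesis to $h$.

(3) Let $E_0:=E$ and $E_{m+1}:=\acc^+(S(E_m)\cap E_m)$.
If $g$ is $E_{m+1}$-wide, then there is $\alpha\in S(E_m)\cap E_m$ with $g^-<\alpha<g^+$.
It follows that $C_g$ has an $E_m$-wide gap: in case (a) because $\alpha\in S(E_m)$, and in case (b) because $\alpha\in E_m$.
By induction on $m$, if $g$ is $E_m$-wide then $G^m(g)$ has an $E$-wide member. Let $E':=\bigcap_{m<\omega}E_m$.
\end{proof}

Next, we label pairs by ordinals below $\lambda$. The labels will allow many predictors to operate in a single filling.

\begin{lemma}\label{labels}
There are functions $s_\gamma:\cf(\lambda)\rightarrow\lambda$, for $\gamma<\kappa$, such that for every $A\in[\lambda]^{<\lambda}$,
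$\ran(s_\gamma)\nsubseteq A$ for all sufficiently large $\gamma<\kappa$.
\end{lemma}
\begin{proof}
Enumerate $[\lambda]^{<\lambda}$ as $\langle A_\zeta\mid\zeta<\kappa\rangle$.
Choose $s_\gamma(k)<\lambda$ outside the set
\[\bigcup\{A_\zeta\mid\zeta<\gamma,\ e_\gamma(\zeta)<\lambda_k,\ |A_\zeta|\le\lambda_k\},\]
which has size at most $\lambda_k$. Then $\ran(s_\gamma)\nsubseteq A_\zeta$ whenever $\zeta<\gamma$.
\end{proof}

Fix such functions, and write $s_h:=s_{h^+}$ for a pair $h$.

\begin{defn}
Let $\rho$ be a cardinal with $\chi\le\rho<\lambda$.
A \emph{$\rho$-system above $\epsilon$} is a sequence $\langle Z_j\mid j<\rho\rangle$, where each $Z_j$ is a barrier at some $\alpha_j>\epsilon$, such that for all $j<\rho$ and $h\in Z_j$,
\[\ran(s_h)\nsubseteq\bigcup\{\ran(s_{h'})\mid j'<j,\ h'\in Z_{j'}\}.\]
\end{defn}

The union on the right has size at most $\rho$.
So for every club $E$ and every $\epsilon<\kappa$, a recursion using Lemmas \ref{barriers}(1) and \ref{labels} produces a $\rho$-system above $\epsilon$ all of whose pairs are $E$-wide.

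\begin{lemma}\label{systems}
For every cardinal $\rho$ with $\chi\le\rho<\lambda$, there is a set $\mathcal H_\rho$ of at most $\lambda$ predictors with the following property.
For all $f:\kappa\rightarrow\kappa$ and $\epsilon<\kappa$, there are a $\rho$-system $\langle Z_j\mid j<\rho\rangle$ above $\epsilon$ and a set $\mathcal H'\in[\mathcal H_\rho]^{\le\chi}$ such that
\[\forall h\in\textstyle\bigcup_{j<\rho}Z_j\ \ \exists F\in\mathcal H'\ \ [F(h)=f(h^-)].\]
\end{lemma}
\begin{proof}
Suppose not. Let $\nu$ and $\mathcal P$ be given by tameness for $\theta:=\rho$. We may assume that $\nu\ge\rho$.
Fix an injective enumeration $\langle a_\gamma\mid\gamma<\kappa\rangle$ of ${}^{\nu^+}\kappa$.
For $\beta<\kappa$ and $y\in\mathcal P$, fix a well-ordering of
$A^{\beta,y}:=\{a_\gamma\mid\gamma<\beta,\ e_\beta(\gamma)\in y\}$. This set has size at most $\nu$.

By recursion on $\xi<\nu^+$, define predictors
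\[F_{\xi,y}(h):=p(A^{h^+,y},\langle f_\zeta(h^-)\mid\zeta<\xi\rangle)\qquad(y\in\mathcal P),\]
and choose $f_\xi$ and $\epsilon_\xi$ witnessing that $\{F_{\xi,y}\mid y\in\mathcal P\}$ cannot serve as $\mathcal H_\rho$.
Define $f:\kappa\rightarrow\kappa$ by $a_{f(\eta)}=\langle f_\xi(\eta)\mid\xi<\nu^+\rangle$, and let $E$ be the club of common closure points of $f$ and all the $f_\xi$.
Take a $\rho$-system $\langle Z_j\mid j<\rho\rangle$ above $\sup_{\xi<\nu^+}\epsilon_\xi$ such that $Z:=\bigcup_{j<\rho}Z_j$ consists of $E$-wide pairs.

As $|Z|\le\rho$, the set $\{e_{h^+}(f(h^-))\mid h\in Z\}$ is covered by the union of some $\mathcal P'\in[\mathcal P]^{\le\chi}$.
So for each $h\in Z$ there is $y_h\in\mathcal P'$ with $a_{f(h^-)}\in A^{h^+,y_h}$.
By \eqref{mistakes}, the set $\bigcup_{h\in Z}M(A^{h^+,y_h},a_{f(h^-)})$ has size at most $\nu$. Pick $\xi<\nu^+$ outside it.
Then $F_{\xi,y_h}(h)=f_\xi(h^-)$ for all $h\in Z$.
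Thus our system and $\{F_{\xi,y}\mid y\in\mathcal P'\}$ contradict the choice of $f_\xi$ and $\epsilon_\xi$.
\end{proof}

For an infinite cardinal $\nu<\lambda$, a \emph{$\nu$-ladder} is a strictly increasing function $\ell:\nu^+\rightarrow\lambda$.
Its \emph{rungs} are the intervals $[\ell(j),\ell(j+1))$ for $j<\nu^+$.

\begin{lemma}\label{ladders}
Let $\nu<\lambda$ be an infinite cardinal.
\begin{enumerate}
\item There is a set $\mathcal L_\nu$ of at most $\lambda$ many $\nu$-ladders such that every subset of $\lambda$ of size $\nu^{+3}$ meets all the rungs of some $\ell\in\mathcal L_\nu$.
\item Given $\nu$-ladders $\langle\ell_i\mid i\in y\rangle$ with $|y|\le\nu$, one can choose a rung $J_i$ of each $\ell_i$ so that the $J_i$ are pairwise disjoint.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\rho:=\nu^{+3}$, so that $\rho<\lambda$.
By Shelah's club-guessing theorem (\cite{Sh:g}; see also \cite{AM}), there is a sequence $\langle c_\delta\mid\delta\in E^\rho_{\nu^+}\rangle$
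such that each $c_\delta$ is a club in $\delta$ of order-type $\nu^+$, and every club in $\rho$ contains some $c_\delta$.
For each $\sigma\le\lambda$ of cofinality $\rho$, fix an increasing, continuous and cofinal map $\psi_\sigma:\rho\rightarrow\sigma$.
Let $\mathcal L_\nu$ consist of the increasing enumerations of all the sets $\psi_\sigma[c_\delta]$.

Let $x\s\lambda$ have size $\rho$. By shrinking it, assume that it has order-type $\rho$, and put $\sigma:=\sup(x)$.
For club many $\xi<\rho$ we have $\psi_\sigma(\xi)\in\acc^+(x)$. Hence $\psi_\sigma[c_\delta]\s\acc^+(x)$ for some $\delta$, and the corresponding ladder is as required.

(2) Each $\sigma_i:=\sup(\ran(\ell_i))$ has cofinality $\nu^+$.
So for every $\sigma\in\{\sigma_i\mid i\in y\}$, the ordinal $\sigma^*:=\sup\{\sigma_i\mid i\in y,\ \sigma_i<\sigma\}$ is less than $\sigma$.
Go through the indices $i$ with $\sigma_i=\sigma$ one at a time, and choose $J_i$ above $\sigma^*$ and above the rungs already chosen for this $\sigma$.
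This is possible since $\cf(\sigma)>|y|$.
The rungs chosen for $\sigma$ lie in $[\sigma^*,\sigma)$, and these intervals are disjoint for distinct $\sigma$.
\end{proof}

The next lemma is the main step. Its point is that the number of options at each pair is bounded by the fixed cardinal $\chi$.

\begin{lemma}\label{menus}
There are a nonempty set $\mathcal F$ of at most $\lambda$ predictors, and sets $\mathcal M(g)$ for $g\in[\kappa]^2$, such that:
\begin{enumerate}
\item $\mathcal M(g)$ consists of at most $\chi$ triples $(m,F,K)$, where $0<m<\omega$, $F\in\mathcal F$ and $K\in[G^m(g)]^{<\lambda}$;
\item for every $f:\kappa\rightarrow\kappa$ there is a club $E\s\kappa$ such that, for every $E$-wide pair $g$,
there are $(m,F,K)\in\mathcal M(g)$ and $h\in K$ with $F(h)=f(h^-)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each $n<\cf(\lambda)$, let $\nu_n\ge\chi$ and $\mathcal P_n\s[\lambda]^{\le\nu_n}$ be given by tameness for $\theta:=\lambda_n$, and put $\rho_n:=\nu_n^{+3}$.
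Enumerate $\mathcal H_{\rho_n}\times\mathcal L_{\nu_n}$, possibly with repetitions, as $\langle(F^n_i,\ell^n_i)\mid i<\lambda\rangle$.
For each $y\in\mathcal P_n$, use Lemma~\ref{ladders}(2) to choose pairwise disjoint rungs $J^{n,y}_i$ of $\ell^n_i$, for $i\in y$.
For each $k<\cf(\lambda)$, merge the predictors indexed by $y$ into a single one:
\[F_{n,y,k}(h):=\begin{cases}F^n_i(h)&\text{if }i\in y\text{ and }s_h(k)\in J^{n,y}_i;\\0&\text{if there is no such }i.\end{cases}\]
Let $\mathcal F$ be the set of all the $F_{n,y,k}$. Its size is at most $\lambda$.

Fix an enumeration $\langle u_\gamma\mid\gamma<\kappa\rangle$ of ${}^{<\kappa}\kappa$.
Let $g$ be a pair, let $n,k<\cf(\lambda)$, and let $0<m<\omega$.
Say that $i<\lambda$ \emph{certifies} $\gamma<\kappa$ at $(g,n,k,m)$ iff for every rung $J$ of $\ell^n_i$ there is $h\in G^m(g)$ such that
\begin{equation}\label{certify}
s_h(k)\in J,\qquad h^-\in\dom(u_\gamma),\qquad F^n_i(h)=u_\gamma(h^-).
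\end{equation}
Let $B$ be the set of all $\gamma<g^+$ with $e_{g^+}(\gamma)<\lambda_n$ that are certified at $(g,n,k,m)$, and choose a certifying index $i_\gamma$ for each $\gamma\in B$.
As $|B|\le\lambda_n$, the set $\{i_\gamma\mid\gamma\in B\}$ is covered by the union of some $\mathcal P'\in[\mathcal P_n]^{\le\chi}$.
For each $y\in\mathcal P'$ and each $\gamma\in B$ with $i_\gamma\in y$, choose $h_{y,\gamma}\in G^m(g)$ satisfying \eqref{certify} for $i:=i_\gamma$ and $J:=J^{n,y}_{i_\gamma}$. Then
\begin{equation}\label{served}
F_{n,y,k}(h_{y,\gamma})=u_\gamma(h_{y,\gamma}^-).
\end{equation}
For each $y\in\mathcal P'$, put the triple $(m,F_{n,y,k},\{h_{y,\gamma}\mid\gamma\in B,\ i_\gamma\in y\})$ into $\mathcal M(g)$.
Doing this for all $n,k,m$ defines $\mathcal M(g)$, and Clause~(1) holds.

To verify Clause~(2), let $f:\kappa\rightarrow\kappa$.
For all $\eta<\kappa$ and $n<\cf(\lambda)$, apply Lemma~\ref{systems} to $f$ to obtain a $\rho_n$-system above $\eta$ and an accompanying subset of $\mathcal H_{\rho_n}$.
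Choose $\delta_\eta<\kappa$ above all the ordinals $\alpha_j$ of the $\cf(\lambda)$ many systems chosen for $\eta$.
Choose $\gamma_\eta$ with $u_{\gamma_\eta}=f\restriction\delta_\eta$.
Let $E$ be the club of closure points of $\eta\mapsto\max\{\delta_\eta,\gamma_\eta\}$.

Let $g$ be $E$-wide, and write $\eta:=g^-$, so that $\delta_\eta,\gamma_\eta<g^+$.
Fix $n$ with $e_{g^+}(\gamma_\eta)<\lambda_n$.

\begin{claim}
There are $k<\cf(\lambda)$ and $m>0$ such that $\gamma_\eta$ is certified at $(g,n,k,m)$.
\end{claim}
\begin{proof}
Let $\langle Z_j\mid j<\rho_n\rangle$ and $\mathcal H'$ be the objects chosen for $\eta$ and $n$.
Each $Z_j$ is a barrier at some $\alpha_j$ with $g^-<\alpha_j<\delta_\eta<g^+$.
So for each $j<\rho_n$ we may choose:
\begin{itemize}
\item $m_j>0$ and $h_j\in Z_j\cap G^{m_j}(g)$, by Lemma~\ref{barriers}(2);
\item $F_j\in\mathcal H'$ with $F_j(h_j)=f(h_j^-)=u_{\gamma_\eta}(h_j^-)$;
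\item $k_j<\cf(\lambda)$ with $s_{h_j}(k_j)\notin\bigcup_{j'<j}\ran(s_{h_{j'}})$, by the definition of a system.
\end{itemize}
Since $\rho_n$ is regular and larger than $\chi$, the triple $(m_j,F_j,k_j)$ has a constant value $(m,F,k)$ on a set $R\s\rho_n$ of size $\rho_n$.
The ordinals $s_{h_j}(k)$, for $j\in R$, are pairwise distinct.
Hence some $\ell\in\mathcal L_{\nu_n}$ has one of them in each of its rungs.
Any $i$ with $(F^n_i,\ell^n_i)=(F,\ell)$ certifies $\gamma_\eta$ at $(g,n,k,m)$.
\end{proof}

Thus $\gamma_\eta$ belongs to the set $B$ associated with $(g,n,k,m)$, and $i_{\gamma_\eta}$ belongs to some $y$ in the associated family $\mathcal P'$.
By \eqref{served}, the triple arising from $y$ and the pair $h_{y,\gamma_\eta}$ are as required.
\end{proof}

We turn to the construction of the fillings.
A \emph{request} is a function $W$ on $[\kappa]^2$ such that each $W(h)$ is either empty or a subset of $(h^-,h^+)$ of size $\lambda$.

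\begin{lemma}\label{filling}
Let $\mathcal W$ be a set of at most $\lambda$ requests.
Suppose that each pair $g$ is assigned a triple $(m_g,W_g,K_g)$ with $0<m_g<\omega$, $W_g\in\mathcal W$ and $K_g\in[G^{m_g}(g)]^{<\lambda}$.

Then there is a coherent sequence $\vec{\mathcal D}$ such that, for all $\alpha\in\acc(\kappa)$ and $D\in\mathcal D_\alpha$,
there are $C\in\mathcal C_\alpha$, $m<\omega$ and $\epsilon<\alpha$ with the following property.
If $g_0\in\gap(C)$, $g_0^-\ge\epsilon$, $g\in G^m(g_0)$, $h\in K_g$ and $W_g(h)\neq\emptyset$, then $\nacc(D)\cap W_g(h)\neq\emptyset$.
\end{lemma}
\begin{proof}
For every pair $g$, every $W\in\mathcal W$ and every $m<\omega$, we define a closed set $U_m(g,W)\s[g^-,g^+]$ containing $g^-$ and $g^+$.
When $W(g)\neq\emptyset$, we also define a point $z(g,W)\in W(g)$.
The definition is by recursion on $g^+$. For each $g$, the sets with positive index are defined first.

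$\br$ For all $m<\omega$ and $W\in\mathcal W$, let
\[U_{m+1}(g,W):=C_g\cup\{g^+\}\cup\bigcup\{U_m(h,W)\mid h\in\gap(C_g)\}.\]
This set is closed, since it arises from a closed set by filling gaps with closed sets.

$\br$ To define $U_0(g,W)$, put
\[U:=U_{m_g}(g,W_g),\qquad P(g):=\{z(h,W_g)\mid h\in K_g,\ W_g(h)\neq\emptyset\}.\]
If $W(g)=\emptyset$, let $U_0(g,W):=U$.
Otherwise, let $\bar P$ be the closure of $P(g)\cup\{g^-\}$.
Since $|\bar P|<\lambda=|W(g)|$, we may pick $z=z(g,W)$ in $W(g)\setminus\bar P$.
Put $z':=\max(\bar P\cap z)$, and let
\[U_0(g,W):=(U\setminus(z',z))\cup\{z\}.\]

An immediate induction on $m$ shows that
\begin{equation}\label{local}
U_m(g,W)\cap[h^-,h^+]=U_0(h,W)\qquad\text{for all }h\in G^m(g).
\end{equation}

\begin{claim}\label{isolated}
$P(g)\s\nacc(U_0(g,W))$ for every pair $g$ and every $W\in\mathcal W$.
\end{claim}
\begin{proof}
Let $h\in K_g$ with $W_g(h)\neq\emptyset$.
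By construction, $z(h,W_g)$ is a non-accumulation point of $U_0(h,W_g)$ that lies in $(h^-,h^+)$.
By \eqref{local}, it is a non-accumulation point of $U=U_{m_g}(g,W_g)$.
In passing from $U$ to $U_0(g,W)$, we remove no point of $P(g)$, and we add at most one point.
\end{proof}

For $\alpha\in\acc(\kappa)$, $C\in\mathcal C_\alpha$, $m<\omega$ and $W\in\mathcal W$, consider the following club in $\alpha$:
\[C[m,W]:=C\cup\bigcup\{U_m(h,W)\mid h\in\gap(C)\}.\]
Let $\mathcal B_\alpha$ be the set of all these clubs, so that $0<|\mathcal B_\alpha|\le\lambda$. Put $\mathcal B:=\bigcup_{\alpha\in\acc(\kappa)}\mathcal B_\alpha$.

\begin{claim}\label{tails}
Suppose that $D$ belongs to $\mathcal B$ or is one of the sets $U_m(g,W)$. If $\sup(D\cap\alpha)=\alpha>0$, then $D\cap\alpha=^*D'$ for some $D'\in\mathcal B_\alpha$.
\end{claim}
\begin{proof}
We first treat the sets $U_m(g,W)$, by induction along their definition. Note that here $\alpha$ is a limit ordinal in $(g^-,g^+]$.

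$\br$ Let $D=U_{m+1}(g,W)$. In case (a), $D\cap\alpha=^*(C_{g^+}\cap\alpha)[m,W]$, which belongs to $\mathcal B_\alpha$.
In case (b), $D\cap\alpha=^*U_m(h,W)\cap\alpha$, and the induction hypothesis applies.

$\br$ Let $D=U_0(g,W)$. If $W(g)\neq\emptyset$, then $\alpha\notin(z',z]$.
So, whether or not $W(g)$ is empty, $D\cap\alpha=^*U_{m_g}(g,W_g)\cap\alpha$, and the preceding case applies.

Finally, let $D=C[m,W]$. If $\sup(C\cap\alpha)=\alpha$, then $D\cap\alpha=(C\cap\alpha)[m,W]\in\mathcal B_\alpha$.
Otherwise $\alpha\in(h^-,h^+]$ for some $h\in\gap(C)$, and $D\cap\alpha=^*U_m(h,W)\cap\alpha$.
\end{proof}

Let $T_\alpha:=\{D\cap\alpha\mid D\in\mathcal B\}$. We show by induction on $\alpha<\kappa$ that $|T_\alpha|\le\lambda$.
The zero and successor steps are clear.
For limit $\alpha$, Claim~\ref{tails} shows that each member of $T_\alpha$ either belongs to $T_\epsilon$ for some $\epsilon<\alpha$,
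or has the form $t\cup(D'\setminus\epsilon)$ with $\epsilon<\alpha$, $t\in T_\epsilon$ and $D'\in\mathcal B_\alpha$. So the bound persists.
It follows that the families $\mathcal D_\alpha:=\{D\in T_\alpha\mid\sup(D)=\alpha\}$, for $\alpha\in\acc(\kappa)$, form a coherent sequence.

Given $D\in\mathcal D_\alpha$, use Claim~\ref{tails} to find $C\in\mathcal C_\alpha$, $m$, $W$ and $\epsilon<\alpha$ with $D\setminus\epsilon=C[m,W]\setminus\epsilon$.
Let $g_0$, $g$ and $h$ be as in the statement of the lemma.
By \eqref{local}, $D\cap[g^-,g^+]=U_0(g,W)$. By Claim~\ref{isolated}, then, $z(h,W_g)\in\nacc(D)\cap W_g(h)$.
\end{proof}

\begin{thm}\label{second}
Under the hypotheses of this section, $\boxtimes^*(\kappa)$ holds.
\end{thm}
\begin{proof}
Suppose not. Let $\mathcal F$ and $\langle\mathcal M(g)\mid g\in[\kappa]^2\rangle$ be given by Lemma~\ref{menus}, and well-order each $\mathcal M(g)$.
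Let $\langle v_\gamma\mid\gamma<\kappa\rangle$ list all functions from $\chi^+$ to $[\kappa]^\lambda$, each one cofinally often.
For $F\in\mathcal F$ and $\xi<\chi^+$, define a request $F^\xi$ by
\[F^\xi(h):=\begin{cases}v_{F(h)}(\xi)&\text{if }v_{F(h)}(\xi)\s(h^-,h^+);\\\emptyset&\text{otherwise}.\end{cases}\]
The set $\mathcal W$ of all these requests has size at most $\lambda$.

We choose cofinal sets $X_\xi\s\kappa$ by recursion on $\xi<\chi^+$.
Once $X_\zeta$ has been chosen, say that a triple $(m,F,K)$ \emph{succeeds at $\zeta$} iff $\emptyset\neq F^\zeta(h)\s X_\zeta$ for some $h\in K$.
For $\xi\le\chi^+$, let $\mathcal M_\xi(g)$ be the set of members of $\mathcal M(g)$ that succeed at every $\zeta<\xi$.

At stage $\xi<\chi^+$, assign to each pair $g$ the triple $(m,F^\xi,K)$, where $(m,F,K):=\min(\mathcal M_\xi(g))$.
If $\mathcal M_\xi(g)$ is empty, assign $(1,W,\emptyset)$ for an arbitrary $W\in\mathcal W$.
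Let $\vec{\mathcal D}^\xi$ be the coherent sequence that Lemma~\ref{filling} produces from this assignment.
Choose a cofinal $X_\xi\s\kappa$ that is not hit by $\vec{\mathcal D}^\xi$.

When the recursion is complete, let $Y_\xi(\eta)$ be the set of the first $\lambda$ elements of $X_\xi$ above $\eta$.
Choose $f:\kappa\rightarrow\kappa$ such that, for all $\eta<\kappa$ and $\xi<\chi^+$,
\[v_{f(\eta)}(\xi)=Y_\xi(\eta)\s f(\eta).\]
Let $E$ be the club given by Lemma~\ref{menus}(2) for $f$.

\begin{claim}\label{few}
If $g$ is $E$-wide, then for all but at most $\chi$ many $\xi<\chi^+$, the triple $\min(\mathcal M_\xi(g))$ exists and succeeds at $\xi$.
\end{claim}
\begin{proof}
Pick $(m,F,K)\in\mathcal M(g)$ and $h\in K$ with $F(h)=f(h^-)$.
As $F$ is a predictor, $f(h^-)<h^+$. So $F^\xi(h)=Y_\xi(h^-)\s X_\xi$ for every $\xi<\chi^+$.
Hence $(m,F,K)\in\mathcal M_{\chi^+}(g)$. Since $|\mathcal M(g)|\le\chi$, the claim follows from Lemma~\ref{least}.
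\end{proof}

Obtain $E'$ from $E$ by Lemma~\ref{barriers}(3). By Lemma~\ref{barriers}(1), there is a barrier $Z$, at some $\alpha$, that consists of $E'$-wide pairs.
For all $g_0\in Z$ and $m<\omega$, pick an $E$-wide pair $g(g_0,m)\in G^m(g_0)$.
We have picked at most $\chi$ pairs. So, by Claim~\ref{few}, there is a single $\xi<\chi^+$ such that $\min(\mathcal M_\xi(g))$ succeeds at $\xi$ for each picked pair $g$.

Let $D\in\mathcal D^\xi_\alpha$, and let $C$, $m$ and $\epsilon$ be as in Lemma~\ref{filling}.
Consider any $g_0\in Z\cap\gap(C)$ with $g_0^-\ge\epsilon$. Put $g:=g(g_0,m)$, and let $(m_g,W_g,K_g)$ be the triple assigned to $g$ at stage $\xi$.
By the choice of $\xi$, there is $h\in K_g$ with $\emptyset\neq W_g(h)\s X_\xi$.
Hence $\nacc(D)$ meets $X_\xi\cap(g_0^-,g_0^+)$.
As $Z$ is a barrier at $\alpha$, such pairs $g_0$ are cofinal in $\alpha$, and so $\sup(\nacc(D)\cap X_\xi)=\alpha$.
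We have shown that $\vec{\mathcal D}^\xi$ hits $X_\xi$, which is a contradiction.
\end{proof}

It remains to collect the results.

\begin{proof}[Proof of the Main Theorem]
By Theorem~\ref{first} in the case of Clause~(1), and by Theorem~\ref{second} in the case of Clause~(2), $\boxtimes^*(\lambda^+)$ holds.
Now apply Fact~\ref{facts}.
\end{proof}

\begin{proof}[Proof of Corollaries A and B]
Since $\lambda$ is uncountable, $\acc(\lambda^+)\cap E^{\lambda^+}_{\neq\cf(\lambda)}$ is stationary.
So Clause~(1) applies to every $\square(\lambda^+,{<}\cf(\lambda))$-sequence.
This gives the first part of Corollary~A and the regular case of Corollary~B.
The singular case of Corollary~B follows from Clause~(2) and Proposition~\ref{tameprop}.

If $2^{\aleph_1}=\aleph_2$ and there are no $\aleph_2$-Souslin trees, then $\square(\aleph_2)$ fails, and hence $\aleph_2$ is weakly compact in $\mathrm L$ by \cite{Tod}.
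Conversely, Mitchell's model \cite{Mit}, obtained from a weakly compact cardinal, satisfies $2^{\aleph_1}=\aleph_2$ and has no $\aleph_2$-Aronszajn trees.
\end{proof}

\end{document}
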